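\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbO}{\mathbb O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ham}{\mathfrak{ham}}
\newcommand{\svect}{\mathfrak{svect}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Growth of Gelfand-Fuks cohomology]{Growth of the Gelfand-Fuks cohomology
of Hamiltonian vector fields and of quantized endomorphism bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

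A deformation quantization of an endomorphism bundle $End(E)$ over a
symplectic manifold of dimension $2n$ is an associative product on
$\Gamma(End(E))[[\hbar]]$ which is locally that of $N\times N$ matrices over
the Weyl algebra. Such products were classified by Aastrup \cite{Aa}, who also
proved an index theorem for them, extending work of Fedosov \cite{Fe} and of
Nest and Tsygan \cite{NT}.

Both results rest on one Lie algebra, the algebra $\fg_{n,N}$ of derivations
of $M_N(\bbA^\hbar)$, where $\bbA^\hbar$ is the formal Weyl algebra. A
quantization determines a flat connection with values in $\fg_{n,N}$, and the
Gelfand-Fuks construction turns classes in
$$H^*(\fg_{n,N},\ \mathfrak u(n)+\mathfrak{su}(N))$$
into de Rham classes. The factors $\hat A$, $e^\theta$ and $ch$ of the index
formula all arise in this way. One would therefore like to know how large this
cohomology is.

The question is much older than the index theorem. For $N=1$ the reduction of
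$\fg_{n,N}$ modulo $\hbar$ is the Lie algebra $\ham_{2n}$ of formal
Hamiltonian vector fields, whose cohomology consists of the universal
characteristic classes of transversely symplectic foliations. In 1970 Gelfand
and Fuks \cite{GF} computed the cohomology of the algebra of all formal vector
fields. It is finite dimensional, because the Euler field forces it into weight
zero. There is no Hamiltonian Euler field, and Gelfand \cite{Ge} posed the
Hamiltonian case as a problem.

Gelfand, Kalinin and Fuks \cite{GKF} determined the part of nonpositive
weight. They also found by computer an unexpected class for $\ham_2$, of
degree $7$ and weight $8$. Perchik \cite{Pe} wrote the generating function of
the Euler characteristics as the constant term of an infinite product, and his
numerical expansion of it revealed many further classes. Metoki \cite{Me}
found a class of degree $9$ and weight $14$. Whether the total cohomology is
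finite dimensional has, to my knowledge, remained open for every $n$; see
\cite{Fu} and \cite{KM} for accounts of the problem.

More is known in the stable range, where $n$ is large compared with the
weight. There the cohomology is governed by graph complexes \cite{Ko}, and
Euler characteristics have been studied in \cite{MSS} and \cite{Bo}. For a
fixed $n$ this range contains only finitely many weights.

\subsection{Contents of the Paper}
We settle the finiteness question. The same argument applies to the algebra
$\svect_d$ of formal vector fields of divergence zero in $d$ variables. All
cohomology is continuous, and has coefficients in $\C$ unless stated otherwise.

\begin{mthm}\label{t1}
For every $n\ge1$ the cohomology of $\ham_{2n}$, absolute or relative to
$\mathfrak{sp}_{2n}$, is infinite dimensional. It is nonzero in arbitrarily
large degrees, and it is not finitely generated as an algebra. The same holds
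for $\svect_d$, absolute or relative to $\mathfrak{sl}_d$, for every $d\geq2$.
\end{mthm}

The other two Cartan series of simple Lie algebras, all vector fields and
contact vector fields, contain their grading element and so have finite
dimensional cohomology. Theorem \ref{t1} thus decides finiteness for all four
series.

The theorem comes from an asymptotic formula. Each of our algebras is graded,
$\fg=\prod_{k\ge-1}\fg_k$, and its cohomology splits into finite dimensional
pieces according to the weight $w$. Put
$$\chi_w=\sum_j(-1)^j\dim H^j(\fg,\fg_0)_w .$$
To each algebra we attach numbers $D$, $a$, $z$ as follows.
$$
\begin{array}{c|ccc}
\fg & D & a & z\\ \hline
\ham_{2n} & 2n & 1 & 2\\
\fg_{n,N} & 2n+1 & N^2/2 & 2\\
\svect_d & d & d-1 & d
\end{array}
$$
With $\zeta$ the Riemann zeta function, we set
$$
\alpha=\frac{\pi}{D+1},\qquad \gamma=\frac{D}{D+1},\qquad
c=(D+1)\cos\alpha\,\Big(\frac{a\,\zeta(D+1)}{D^D}\Big)^{1/(D+1)} .
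$$
The main technical result, proved in section \ref{saddle}, is the following.

\begin{mthm}\label{t2}
We have $\chi_w=0$ unless $z$ divides $w$. As $w\to\infty$ through the
multiples of $z$,
$$\chi_w=M(w)\big(\cos\vartheta(w)+o(1)\big),$$
where $M>0$ and $\vartheta$ are smooth real functions with
$$\log M(w)\sim c\,w^\gamma,\qquad
\vartheta'(w)\sim c\,\gamma\tan\alpha\cdot w^{\gamma-1}.$$
\end{mthm}

For $\ham_2$, for example, $\log M(w)\sim\frac32(\zeta(3)/4)^{1/3}w^{2/3}$.

Let $\fh\subset\fg_0$ be the complexification of $\mathfrak u(n)$ in the case
of $\ham_{2n}$, and of $\mathfrak u(n)+\mathfrak{su}(N)$ in the case of
$\fg_{n,N}$. For $\svect_d$ put $\fh=\fg_0$. The next theorem shows that, on a
logarithmic scale, the cohomology has the same order of growth as the whole
cochain complex.

\begin{mthm}\label{t3}
Let $\fg$ be one of the three algebras and let $\fk$ be $0$, $\fh$ or $\fg_0$.
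There are a constant $c'$ and a set $W$, of density one among the positive
multiples of $z$, such that
$$(c-o(1))\,w^\gamma\ \le\ \log\dim H^*(\fg,\fk)_w\ \le\ c'w^\gamma,
\qquad w\in W .$$
If $\fk\ne0$, the lower bound holds for the even cohomology alone on a subset
of density one half, and likewise for the odd cohomology.
\end{mthm}

For deformation quantizations this has the following consequence.

\begin{mthm}\label{t4}
Let $n,N\ge1$.
\begin{enumerate}
\item In almost every even weight $w$, the logarithm of the dimension of
$H^*(\fg_{n,N},\fh)_w$ is of order $w^{(2n+1)/(2n+2)}$. The subalgebra
generated by the coefficients of $\theta$ and the Chern-Weil classes of $\fh$
has dimension at most $\exp(O(\sqrt w))$ in weight $w$.
\item The cohomology of $(\fg_{n,N},\fh)$ formed with $\hbar$-linear cochains
with values in $\C[[\hbar]]$ is nonzero in arbitrarily large degrees. In
particular it is not a finitely generated $\C[[\hbar]]$-module.
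\end{enumerate}
\end{mthm}

So the classes in the index formula account for a vanishing fraction of the
universal characteristic classes of quantized endomorphism bundles.

The proofs have three ingredients.
\begin{enumerate}
\item The expression of $\sum\chi_wt^w$ as the integral of an infinite product
over a compact group. This is Perchik's starting point.
\item A sharp bound for the product on the circle $|t|=e^{-s}$. The maximum is
not attained for real $t$, but where $-\log t$ has argument close to
$\pm\alpha$. An elementary inequality shows that all terms of the logarithm of
the product are maximal there at the same time.
\item The saddle point method at these complex points.
\end{enumerate}
The idea of using complex parameters to see past the cancellation between even
and odd degrees comes from the physics literature on superconformal indices
\cite{CKKN}, where oscillations like those of Theorem \ref{t2} were also
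observed \cite{Mu}. The expansion of the product follows the classical
treatment of plane partitions \cite{Wr}. No result of these papers is used.

The method counts classes without constructing them. It does not decide whether
the new classes are nonzero on actual foliations, nor whether they survive when
$\hbar$ is inverted.

\section{The Lie Algebras and their Characters}\label{alg}

Let $V=\C^d$, regarded as the space of linear functions, and let
$\bbO=\prod_{k\ge0}S^kV$. Each of the algebras below carries an action of a
compact connected group $K=K_1\times K_2$, where $K_1\subset SU(V)$ is simple.

\medskip
\textbf{Example 1.} Let $d=2n$. Then $\ham_{2n}=\bbO/\C$ with the Poisson
bracket, and its part of weight $k$ is $S^{k+2}V$. The group $K_1$ is the
compact symplectic group $Sp(n)$, and $K_2$ is trivial.

\medskip
\textbf{Example 2.} Let $d=2n$ and let $\bbA^\hbar$ be $\bbO[[\hbar]]$ with
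the Moyal product. We give $V$ weight $1$ and $\hbar$ weight $2$, and put
$$\fg_{n,N}=\big(\hbar^{-1}\bbA^\hbar\cdot1+M_N(\bbA^\hbar)\big)\big/
\hbar^{-1}\C[[\hbar]],$$
with the commutator as bracket. This is the algebra $\fg$ of \cite{Aa} without
the reality condition on the leading term. We regard it as a Lie algebra over
$\C$. The group is $K=Sp(n)\times PU(N)$. Separating scalar from traceless
matrices gives an isomorphism of graded $K$-modules
\begin{equation}\label{split}
\fg_{n,N}\simeq\big(\ham_{2n}\oplus(\mathfrak{sl}_N\otimes\bbO)\big)[[\hbar]].
\end{equation}

\medskip
\textbf{Example 3.} Let $d\geq 2$. The part of weight $k$ of $\svect_d$ is the
kernel of the divergence $V^*\otimes S^{k+1}V\to S^kV$, which is a surjective
map. Here $K_1=SU(d)$ and $K_2$ is trivial.

\medskip
From now on $\fg$ is any one of these algebras. Elements of $K$ are written
$g=(x,u)$, and $x_1,\dots,x_d$ are the eigenvalues of $x$ on $V$. In Examples 1
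and 3 everything involving $u$ is to be omitted. The letter $C$ denotes
positive constants depending only on $\fg$. The following properties can be
read off from the definitions.
\begin{enumerate}
\item[(i)] $\fg_0$ is the complexified Lie algebra of $K$, and
$\fg_{-1}\simeq V^*$.
\item[(ii)] For $k\ge1$ we have $\dim\fg_k\le Ck^{D-1}$, and each eigenvalue
of $(x,1)$ on $\fg_k$ is a product of at most $k+2$ of the numbers
$x_j^{\pm1}$.
\item[(iii)] If $\omega^z=1$, then the scalar $\omega$ lies in $K_1$ and acts
on $\fg_k$ by $\omega^k$.
\end{enumerate}

For $|t|<1$ define the character of the positive part,
$$f(t,g)=\sum_{k\ge1}t^k\tr(g\,|\,\fg_k).$$
Since $\sum_{k\ge1}k^{D-1}e^{-sk}\le Cs^{-D}$ for all $s>0$, property (ii)
gives
\begin{equation}\label{crude}
|f(t,g)|\le Cs^{-D}\qquad\text{for }|t|=e^{-s},\ s>0,\ g\in K .
\end{equation}
Put $y_j=tx_j$ for $1\le j\le d$. In Example 2, where $D=d+1$, put also
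$y_D=t^2$.

\begin{lemma}\label{char}
We have
$$f(t,g)=\frac{p(t,g)}{\prod_{j=1}^D(1-y_j)}+r(t,g),$$
where in Examples 1, 2 and 3 respectively
$$p=t^{-2},\qquad p=t^{-2}+|\tr u|^2-1,\qquad p=\sum_{j=1}^dy_j^{-1}-1 .$$
The remainder is $O((1-|t|)^{-1})$ for $\frac12\le|t|<1$, uniformly for $u\in
K_2$ and for $x$ in compact subsets of the complexification of $K_1$.
\end{lemma}

\begin{proof}
The graded character of $\bbO$ is $P=\prod_{j\le d}(1-y_j)^{-1}$. Hence the
graded characters of the three algebras are
$$t^{-2}(P-1),\qquad \frac{t^{-2}(P-1)+(|\tr u|^2-1)P}{1-t^2},\qquad
(t^{-1}\tr x^{-1}-1)P .$$
To obtain $f$ one subtracts the terms of weight $-1$ and $0$. These go into
$r$, together with $-t^{-2}$ in Example 1 and $-t^{-2}/(1-t^2)$ in Example 2.
\end{proof}

As $D\ge2$, the remainder is of smaller order than the bound (\ref{crude}).

\section{Lie Algebra Cohomology}\label{coh}

The complex of continuous cochains is $C^*(\fg)=\Lambda^*(\bigoplus_k\fg_k^*)$,
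and elements of $\fg_k^*$ are given weight $k$. If $\fk$ is the complexified
Lie algebra of a closed connected subgroup $L\subset K$, then $C^*(\fg,\fk)$
consists of the $L$-invariant cochains on $\fg/\fk$. The differential preserves
the weight.

\begin{lemma}\label{size}
Let $w\geq1$.
\begin{enumerate}
\item Nonzero cochains of weight $w$ have degree at most $w+2d+\dim\fg_0$.
\item For fixed $j$, $\dim C^j(\fg)_w$ is bounded by a polynomial in $w$.
\item There is a constant $c'$ with $\dim C^*(\fg)_w\le\exp(c'w^\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero monomial has at most $d$ factors of weight $-1$ and at most
$\dim\fg_0$ factors of weight $0$. The weights of its other factors therefore
add up to at most $w+d$. This gives (1), and by (ii) also (2). For $0<s\le1$,
$$e^{-sw}\dim C^*(\fg)_w\le\prod_{k\ge-1}(1+e^{-sk})^{\dim\fg_k}
\le \exp(Cs^{-D}).$$
Taking $s=w^{-1/(D+1)}$ gives (3).
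\end{proof}

For $0<|t|<1$ put
$$\Phi(t,g)=-\sum_{m\ge1}\frac{f(t^m,g^m)}{m},$$
$$
E(t,g)=\prod_{k\ne0}\det(1-t^kg\,|\,\fg_k)
=e^{\Phi(t,g)}\prod_{j=1}^d(1-y_j^{-1}).
$$
The two expressions for $E$ agree by the power series of the logarithm. Haar
measures will always have mass one.

\begin{proposition}\label{int}
For every $s>0$,
\begin{equation}\label{cauchy}
\chi_w=\frac1{2\pi}\int_{-\pi}^{\pi}\int_K t^{-w}E(t,g)\,dg\,d\tau,
\qquad t=e^{-s-i\tau}.
\end{equation}
Moreover $\chi_w=0$ unless $z$ divides $w$.
\end{proposition}

\begin{proof}
The coefficient of $t^w$ in $E(t,g)$ is the alternating sum of the traces of
$g^{-1}$ on the weight $w$ part of $\Lambda^*(\fg/\fg_0)^*$. Integration over
$K$ gives the Euler characteristic of the invariants, which is $\chi_w$. The
expansion converges absolutely by Lemma \ref{size}, so Cauchy's formula
applies. The last statement follows from (iii).
\end{proof}

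Let $\Gamma$ be the group of order $2z$ acting on the pairs $(t,g)$ and
generated by
$$(t,x,u)\mapsto(\omega t,\omega^{-1}x,u)\quad(\omega^z=1),\qquad
(t,g)\mapsto(\bar t,g^{-1}).$$
The maps of the first kind preserve $f$, $\Phi$ and $E$, by (iii). The last map
replaces them by their complex conjugates.

\subsection{Change of the Subalgebra}

\begin{lemma}\label{change}
\begin{enumerate}
\item In Examples 1 and 2 the Euler characteristic of $H^*(\fg,\fh)_w$ is
$2^n\chi_w$.
\item There is a polynomial $R$ with
$\dim H^*(\fg,\fg_0)_w\le R(w)\dim H^*(\fg)_w$ for all $w\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The subgroup $L=U(n)\times K_2$ has the same rank as $K$, and the quotient
of the orders of the two Weyl groups is $2^n$. Weyl's integration formula,
applied to both groups, gives for every class function $F$ on $K$
$$\int_L\det(1-g\,|\,\fg_0/\fh)\,F(g)\,dg=2^n\int_KF(g)\,dg .$$
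Take $F=E(t,\cdot)$ and argue as in Proposition \ref{int}.

(2) The projection $\fg\to\fg_0$ is a connection, so it makes $C^*(\fg)_w$ a
module over the Weil algebra of $\fg_0$. By Cartan's theorem the equivariant
cohomology of such a module equals the cohomology of its basic subcomplex,
which here is $H^*(\fg,\fg_0)_w$. The spectral sequence of the Cartan model has
first term $S(\fg_0^*)^K\otimes H^*(\fg)_w$, with $\fg_0^*$ placed in degree
two. For both facts see \cite[Chapters 4--6]{GS}. By Lemma \ref{size}(1) only
polynomials of degree $O(w)$ can contribute to the limit, and they span a space
of dimension polynomial in $w$.
\end{proof}

\section{The Maximum of the Integrand}\label{max}

We now locate the points at which the integrand of (\ref{cauchy}) is largest.
Put
$$\kappa=\cos^{D+1}\alpha,\qquad A=a\kappa\,\zeta(D+1),\qquad
\lambda=1+i\tan\alpha .$$
Since $\lambda=e^{i\alpha}/\cos\alpha$, we have
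\begin{equation}\label{lam}
\lambda^{D+1}=-1/\kappa .
\end{equation}

\begin{lemma}\label{trig}
For $\varphi_1,\dots,\varphi_D\in(-\frac\pi2,\frac\pi2)$,
$$-\cos(\varphi_1+\dots+\varphi_D)\prod_{j=1}^D\cos\varphi_j\le\kappa .$$
Equality holds only if all $\varphi_j$ equal $\alpha$ or all equal $-\alpha$.
\end{lemma}

\begin{proof}
We may assume that the left hand side is positive. Then there is
$\varphi_0\in(-\frac\pi2,\frac\pi2)$ with
$\varphi_0+\dots+\varphi_D\equiv\pi$ modulo $2\pi$, and the left hand side is
$\prod_{j=0}^D\cos|\varphi_j|$. We have $\sum_{j=0}^D|\varphi_j|\ge\pi$, and
$\log\cos$ is strictly concave and strictly decreasing on $[0,\frac\pi2)$. The
inequality follows. Equality forces $|\varphi_j|=\alpha$ for all $j$, and then
the congruence forces the signs to agree.
\end{proof}

In the rest of this section we consider sequences of pairs $(t,g)$ with
$|t|=e^{-s}$, $s\to0$ and $g\in K$. The index of the sequence is suppressed.

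\begin{definition}
Such a sequence is called extremal if $u\to1$ and one can write
$$t=e^{-s\mu},\qquad x=\exp(isX),$$
with $\mu\to\lambda$, with $iX$ in the Lie algebra of $K_1$, and with $X\to0$.
\end{definition}

\begin{lemma}\label{first}
Along every sequence, $\limsup\big(-s^D\Re f(t,g)\big)\le a\kappa$. If
$-s^D\Re f(t,g)\to a\kappa$, then an element of $\Gamma$ carries some
subsequence to an extremal one.
\end{lemma}

\begin{proof}
Write $|y_j|=e^{-\rho_js}$. Thus $\rho_j=1$, except that $\rho_D=2$ in
Example 2. The numbers $\rho_js/(1-y_j)$ are bounded. After passing to a
subsequence we may assume that they converge to limits $v_j$, and that $t$ and
$g$ converge. If some $v_j$ is zero, then $s^Df\to0$ by Lemma \ref{char}.

Suppose that no $v_j$ is zero. Then $1-y_j=O(s)$ for all $j$, so we can write
$$y_j=\exp\big(-\rho_js(1+i\tau_j)\big),\qquad \tau_j\to\tan\varphi_j,\qquad
v_j=\cos\varphi_j\,e^{-i\varphi_j},$$
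with $|\varphi_j|<\frac\pi2$. It follows that $t^z\to1$. Indeed, in Examples 1
and 2 the eigenvalues of $x$ come in inverse pairs, so $t^2$ is a product of
two of the $y_j$. In Example 3 we have $t^d=\prod_j y_j$.

Consequently $p/\prod_j\rho_j$ tends to a real number $a'$. In Examples 1 and 3
we have $a'=a$. In Example 2 we have $a'=\frac12\lim|\tr u|^2\in[0,a]$, and
$a'=a$ only if $u\to1$ in $PU(N)$. By Lemmas \ref{char} and \ref{trig},
$$-s^D\Re f\ \longrightarrow\
-a'\cos\Big(\sum_j\varphi_j\Big)\prod_j\cos\varphi_j\ \le\ a\kappa .$$
This proves the first statement.

In the case of equality, $a'=a$ and the $\varphi_j$ all equal $\alpha$ or all
equal $-\alpha$. After applying an element of $\Gamma$ we may assume that
$t\to1$ and that $\varphi_j=\alpha$. Then $x\to1$ as well. Write
$t=e^{-s\mu}$ and $x=\exp(isX)$ using the logarithms near zero, and let $\xi_j$
be the eigenvalues of $X$. Then $\Re\mu=1$, $\sum_j\xi_j=0$ and
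$$\Im\mu-\xi_j=\tau_j\to\tan\alpha,\qquad 1\le j\le d .$$
Averaging over $j$ gives $\mu\to\lambda$, and hence $X\to0$.
\end{proof}

\begin{proposition}\label{global}
Along every sequence, $\limsup s^D\Re\Phi(t,g)\le A$. If $s^D\Re\Phi(t,g)\to
A$, then an element of $\Gamma$ carries some subsequence to an extremal one.
\end{proposition}

\begin{proof}
We have
$$s^D\Re\Phi(t,g)=\sum_{m\ge1}m^{-D-1}\big(-(ms)^D\Re f(t^m,g^m)\big).$$
By (\ref{crude}) the expressions in parentheses are bounded, uniformly in $m$.
By Lemma \ref{first}, applied to $(t^m,g^m)$, each of them has upper limit at
most $a\kappa$. Fatou's lemma gives the bound $a\kappa\zeta(D+1)=A$. It also
shows that the sum can tend to $A$ only if the term with $m=1$ tends to
$a\kappa$. Lemma \ref{first} then gives the second statement.
\end{proof}

\section{The Saddle Points}\label{saddle}

For a large real number $w$ put
$$\delta=(DA/w)^{1/(D+1)} .$$
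By the definition of $c$,
\begin{equation}\label{scale}
w\delta=DA\,\delta^{-D},\qquad (D+1)A\,\delta^{-D}=c\,w^\gamma,\qquad
\delta=c\,\gamma\,w^{\gamma-1}.
\end{equation}

Let $\xi$ range over the complexified Lie algebra of a maximal torus of $K_1$,
and let $\xi_1,\dots,\xi_d$ be its eigenvalues on $V$. Their sum is zero. On
the domain $\Re\mu>\frac12$, $\max_j|\xi_j|<\frac1{12}$ define
$$G_w(\mu,\xi)=DA\mu+\delta^D\,\Phi\big(e^{-\delta\mu},(e^{i\delta\xi},1)\big).$$
Thus $t^{-w}e^{\Phi}=\exp(\delta^{-D}G_w)$ at $t=e^{-\delta\mu}$,
$g=(e^{i\delta\xi},1)$.

\begin{lemma}\label{limit}
The functions $G_w$ are holomorphic. As $w\to\infty$ they converge, locally
uniformly and with all derivatives, to
$$G(\mu,\xi)=A\Big(D\mu+\lambda^{D+1}\mu^{d-D}
\prod_{j=1}^d(\mu-i\xi_j)^{-1}\Big).$$
\end{lemma}

\begin{proof}
Let $t$ and $g$ be as above. By (ii), the eigenvalues of $t^kg$ on $\fg_k$,
$k\ge1$, have modulus at most
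$e^{-\delta k/2+\delta(k+2)/12}\le e^{-\delta k/4}$. Therefore
$$|\delta^Df(t^m,g^m)|\le Cm^{-D}$$
on the whole domain. So the series for $\delta^D\Phi$ converges uniformly, and
its sum is holomorphic and bounded independently of $w$. For fixed $m$, Lemma
\ref{char} gives
$$\delta^Df(t^m,g^m)\longrightarrow a\,m^{-D}\mu^{d-D}
\prod_{j=1}^d(\mu-i\xi_j)^{-1}.$$
We sum over $m$ by dominated convergence, and use
$-a\zeta(D+1)=A\lambda^{D+1}$, which follows from (\ref{lam}). This gives
pointwise convergence, and Vitali's theorem gives the rest.
\end{proof}

Since $\sum_j\xi_j=0$, the Taylor expansion of $G$ at $(\lambda,0)$ is
\begin{equation}\label{taylor}
G(\lambda+i\sigma,\xi)=(D+1)A\lambda-\frac{A}{2\lambda}
\Big(D(D+1)\sigma^2+\sum_j\xi_j^2\Big)+\cdots,
\end{equation}
where the dots stand for terms of order at least three. In particular $\lambda$
is a simple zero of $\partial_\mu G(\cdot,0)$. By Hurwitz's theorem, for large
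$w$ the function $\partial_\mu G_w(\cdot,0)$ has exactly one zero $\mu_w$ in a
fixed small disc about $\lambda$. This zero is simple, depends smoothly on $w$,
and tends to $\lambda$. Put $\varepsilon_w=\delta\mu_w$ and
$$S(w)=\delta^{-D}G_w(\mu_w,0)=w\varepsilon_w+\Phi(e^{-\varepsilon_w},1).$$
As $\varepsilon_w$ is a critical point of
$\varepsilon\mapsto w\varepsilon+\Phi(e^{-\varepsilon},1)$, we have
$S'(w)=\varepsilon_w$. Hence by (\ref{scale})
\begin{equation}\label{action}
S(w)\sim\lambda c\,w^\gamma,\qquad S'(w)\sim\lambda c\,\gamma\,w^{\gamma-1}.
\end{equation}

\subsection{The Expansion at a Saddle Point}
We shall use (\ref{cauchy}) with $s=\Re\varepsilon_w$, so that $s/\delta\to1$.
Near the saddle point we introduce coordinates $Z=(\sigma,X,Y)$ by
\begin{equation}\label{coord}
t=e^{-\delta(\mu_w+i\sigma)},\qquad x=\exp(i\delta X),\qquad u=\exp(iY).
\end{equation}
Here $\sigma$ is real, $iX$ lies in the Lie algebra of $K_1$, and $Y$ is a
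traceless Hermitian $N\times N$ matrix. Write
$|Z|^2=\sigma^2+\tr X^2+\tr Y^2$ and
$$q(Z)=\frac{A}{2\lambda}\big(D(D+1)\sigma^2+\tr X^2\big)
+\frac{\kappa\lambda N\zeta(D-1)}{2}\,\tr Y^2 .$$
The last term is present only in Example 2, where $D\ge3$. Both $\lambda$ and
$1/\lambda$ have positive real part, so $\Re q$ is positive definite.

\begin{lemma}\label{local}
In the coordinates (\ref{coord}),
$$t^{-w}e^{\Phi(t,g)}=\exp\Big(S(w)-\delta^{-D}\big(q(Z)+e_w(Z)\big)\Big),$$
where $e_w(Z)/|Z|^2\to0$ as $w\to\infty$ and $Z\to0$ jointly.
\end{lemma}

\begin{proof}
Since $\Phi$ is a class function, we may take $X=\xi$ in the Cartan subalgebra.
Suppose first that $Y=0$. The function $G_w$ is invariant under the Weyl group
of $K_1$, which fixes no nonzero linear form. Hence
$\partial_\xi G_w(\mu,0)=0$, and $(\mu_w,0)$ is a critical point of $G_w$. By
Lemma \ref{limit} its Hessian there tends to that of $G$ at $(\lambda,0)$, and
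its third derivatives are uniformly bounded nearby. The claim for $Y=0$ follows
from (\ref{taylor}).

It remains to treat the dependence on $u$ in Example 2. Let
$$b(t,x)=\prod_{j=1}^D(1-y_j)^{-1}-1$$
be the character of the part of positive weight of $\bbO[[\hbar]]$. It obeys
the bound (\ref{crude}), for the same reason as $f$. By (\ref{split}),
$$\delta^D\big(\Phi(t,(x,u))-\Phi(t,(x,1))\big)
=\sum_{m\ge1}\frac{N^2-|\tr u^m|^2}{m}\ \delta^Db(t^m,x^m).$$
If $\phi_1,\dots,\phi_N$ are the eigenvalues of $Y$, then
$$0\le N^2-|\tr u^m|^2=\sum_{k,l}\big(1-\cos m(\phi_k-\phi_l)\big)
\le Nm^2\tr Y^2 ,$$
and for fixed $m$ the ratio of the two sides of the last inequality tends to
$1$ as $Y\to0$. Moreover $|\delta^Db(t^m,x^m)|\le Cm^{-D}$, and
$\delta^Db(t^m,x^m)\to\frac12(m\lambda)^{-D}$ as $w\to\infty$ and $Z\to0$. The
series $\sum m^{1-D}$ converges because $D\ge3$. By dominated convergence the
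sum, divided by $\tr Y^2$, tends to
$$\tfrac12N\zeta(D-1)\lambda^{-D}=-\tfrac12\kappa\lambda N\zeta(D-1).$$
This is the remaining term of $-q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The first statement is part of Proposition \ref{int}. Let $w$ be a large
multiple of $z$. By Lemma \ref{local} we can fix $\eta>0$ so small that
$|e_w(Z)|\le\frac12\Re q(Z)$ for $|Z|\le\eta$ and all large $w$. We also take
$\eta<\frac12\tan\alpha$, and small enough for (\ref{coord}) to be a chart. Let
$U_w$ be the subset $|Z|\le\eta$ of the domain of integration in
(\ref{cauchy}). For large $w$ its $2z$ translates under $\Gamma$ are disjoint.

\textit{The complement of the translates.} Any extremal sequence on our circles
eventually lies in $U_w$, because $\mu_w\to\lambda$ and $s/\delta\to1$.
Proposition \ref{global} therefore gives $\beta>0$ such that, for large $w$,
$$\Re\Phi\le(A-\beta)s^{-D}\qquad\text{outside }\Gamma U_w .$$
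The factor $\prod_{j\le d}(1-y_j^{-1})$ is bounded and $|t^{-w}|=e^{sw}$. By
(\ref{scale}), this region contributes at most
\begin{equation}\label{outer}
\exp\Big(\big((D+1)A-\beta+o(1)\big)\delta^{-D}\Big)
=\exp\Big(\Re S(w)-(\beta+o(1))\delta^{-D}\Big)
\end{equation}
in absolute value.

\textit{The set $U_w$.} Let $I(w)$ be its contribution. On $U_w$ the measure
$dg\,d\tau/2\pi$ equals $\delta^{1+\dim K_1}J(\delta X,Y)\,dZ$, where $J$ is
smooth and positive. The function
$$\delta^{-d}\prod_{j\le d}(1-y_j^{-1})$$
is bounded on $U_w$, uniformly in $w$, and tends to $(-\lambda)^d$ as
$w\to\infty$ and $Z\to0$. Substitute $Z=\delta^{D/2}Z'$. By Lemma \ref{local}
the integrand, divided by $\delta^de^{S(w)}$, converges pointwise in $Z'$. By
the choice of $\eta$ it is dominated by $C\exp(-\frac12\Re q(Z'))$. Hence
$$I(w)=(B+o(1))\,\delta^{\,l}e^{S(w)},\qquad
B=(-\lambda)^dJ(0,0)\int e^{-q(Z')}\,dZ',$$
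where $l=d+1+\dim K_1+\frac D2(1+\dim K)$. The Gaussian integral is a product
of integrals $\int_{\mathbb R} e^{-\nu r^2}dr=\sqrt{\pi/\nu}$ with $\Re\nu>0$.
So $B\ne0$.

\textit{The sum.} Since $z$ divides $w$, exactly $z$ of the translates of $U_w$
contribute $I(w)$, and the other $z$ contribute $\overline{I(w)}$. The bound
(\ref{outer}) is $o(\delta^{\,l}e^{\Re S(w)})$. We obtain
$\chi_w=M(w)(\cos\vartheta(w)+o(1))$ with
$$M(w)=2z|B|\,\delta^{\,l}e^{\Re S(w)},\qquad\vartheta(w)=\Im S(w)+\arg B .$$
The asymptotics of $\log M$ and $\vartheta'$ follow from (\ref{action}), as
$\Re\lambda=1$ and $\Im\lambda=\tan\alpha$.
\end{proof}

\section{Growth of the Cohomology and Characteristic Classes}\label{growth}

In this section densities are taken among the positive multiples of $z$.

\begin{lemma}\label{dense}
There is a set $W$ of density one on which $\chi_w\neq0$ and
$\log|\chi_w|\sim c\,w^\gamma$. Each sign of $\chi_w$ occurs with density one
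half.
\end{lemma}

\begin{proof}
For large $j$ let $w_j$ be the real number with $\vartheta(w_j)=2\pi j$. Since
$\vartheta'(w)$ is asymptotic to a positive multiple of $w^{-1/(D+1)}$, we have
$$w_{j+1}-w_j\to\infty,\qquad w_{j+1}/w_j\to1,$$
and $\vartheta'$ is constant up to a factor $1+o(1)$ on $[w_j,w_{j+1}]$. So the
values of $\vartheta$ at the multiples of $z$ are equidistributed modulo
$2\pi$.

For $k\ge1$ let $W_k$ be the set of multiples $w$ of $z$ with
$|\cos\vartheta(w)|\ge1/k$. Its density tends to one as $k\to\infty$. For large
$w\in W_k$, Theorem \ref{t2} shows that $\chi_w$ has the sign of
$\cos\vartheta(w)$ and that
$$M(w)/2k\le|\chi_w|\le2M(w).$$
Take for $W$ the set of $w$ with $w\in W_{k(w)}$, where $k(w)$ tends to
infinity sufficiently slowly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
The upper bound is Lemma \ref{size}(3). The even part of $H^*(\fg,\fg_0)_w$ has
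dimension at least $\chi_w$, and the odd part has dimension at least $-\chi_w$.
So for $\fk=\fg_0$ the assertions follow from Lemma \ref{dense}. For $\fk=\fh$
they follow in the same way from Lemma \ref{change}(1). For $\fk=0$ use Lemma
\ref{change}(2).
\end{proof}

Theorem \ref{t1} is contained in the next statement.

\begin{thm}\label{infinite}
For each of the algebras $\fg$ and for $\fk=0$, $\fh$ or $\fg_0$, the algebra
$H^*(\fg,\fk)$ is infinite dimensional, nonzero in arbitrarily large degrees,
and not finitely generated.
\end{thm}

\begin{proof}
By Theorem \ref{t3}, $\dim H^*(\fg,\fk)_w$ is not bounded by any polynomial in
$w$. If the cohomology vanished above some degree, Lemma \ref{size}(2) would
give such a bound. If it were generated by finitely many classes, we could take
them homogeneous and of positive degree. By Lemma \ref{size}(1) the weight $w$
part would then be spanned by monomials of length $O(w)$ in these classes. This
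again gives a polynomial bound.
\end{proof}

\subsection{Classes of Deformation Quantizations}
Let $\fg=\fg_{n,N}$. By construction it has a central extension by
$\hbar^{-1}\C[[\hbar]]$. Lift each element of $\fg$ to the representative whose
trace has zero constant term in $\bbO$. This lift is graded and
$K$-equivariant, and its curvature is a relative cocycle
$$\theta=\sum_{j\ge-1}\hbar^j\theta_j,\qquad \theta_j\in C^2(\fg,\fh)_{2j}.$$
Under the Gelfand-Fuks construction it gives the characteristic class of the
quantization. The classes $\hat A$ and $ch$ are Chern-Weil classes of $\fh$ and
have weight zero. See \cite{Aa} for these constructions.

We also consider the complex $C^*_\hbar$ of continuous
$\C[[\hbar]]$-multilinear cochains of $(\fg,\fh)$ with values in
$\C[[\hbar]]$. Put $\bar\fg=\fg/\hbar\fg$. Through (\ref{split}), $C^*_\hbar$
is the space $C^*(\bar\fg,\fh)[[\hbar]]$, and its differential reduces modulo
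$\hbar$ to that of $\bar\fg$.

\begin{proof}[Proof of Theorem \ref{t4}]
(1) The first assertion is Theorem \ref{t3} with $D=2n+1$. For the second,
consider a nonzero monomial of weight $w$ in the $\theta_j$ and in a finite set
of generators of the Chern-Weil classes. Since
$\theta_{-1}\in\Lambda^2\fg_{-1}^*$, this factor occurs at most $n$ times. The
indices of the factors $\theta_j$ with $j\ge1$ therefore form a partition of an
integer not exceeding $w/2+n$. There are $\exp(O(\sqrt w))$ such partitions.
The remaining generators have weight zero and are finite in number. By Lemma
\ref{size}(1) they occur $O(w)$ times, so they contribute only a polynomial
factor.

(2) For $P,Q\in\mathfrak{sl}_N$ and $f_1,f_2\in\bbO$, the commutator of
$P\otimes f_1$ and $Q\otimes f_2$ is $[P,Q]\otimes f_1f_2$ modulo
$\hbar M_N(\bbA^\hbar)$, and the image of the latter space lies in $\hbar\fg$.
Hence
$$\bar\fg\simeq\ham_{2n}\ltimes(\mathfrak{sl}_N\otimes\bbO).$$
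The inclusion of $\ham_{2n}$ and the projection onto it respect the subalgebras
$\fh$ of the two algebras, and their composite is the identity. So
$H^*(\ham_{2n},\mathfrak u(n)_\C)$ is a direct summand of $H^*(\bar\fg,\fh)$.
By Theorem \ref{infinite}, $H^j(\bar\fg,\fh)\neq0$ for arbitrarily large $j$.
Finally, multiplication by $\hbar$ is injective on $C^*_\hbar$ with cokernel
$C^*(\bar\fg,\fh)$, so there are exact sequences
$$H^j(C^*_\hbar)\longrightarrow H^j(\bar\fg,\fh)\longrightarrow
H^{j+1}(C^*_\hbar).$$
Whenever the middle term is nonzero, so is one of the outer terms.
\end{proof}

\begin{thebibliography}{CKKN}

\bibitem[Aa]{Aa} J. Aastrup, \emph{Deformation quantization of endomorphism
bundles}, arXiv preprint, December 2002.

\bibitem[Bo]{Bo} M. Borinsky, \emph{On the Euler characteristic of the
commutative graph complex and the top weight cohomology of the moduli space of
curves}, arXiv preprint, 2024.

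\bibitem[CKKN]{CKKN} S. Choi, J. Kim, S. Kim and J. Nahmgoong, \emph{Large AdS
black holes from QFT}, arXiv:1810.12067.

\bibitem[Fe]{Fe} B. Fedosov, \emph{A simple geometrical construction of
deformation quantization}, J. Differential Geom. 40 (1994), 213--238.

\bibitem[Fu]{Fu} D. B. Fuks, \emph{Cohomology of infinite-dimensional Lie
algebras}, Consultants Bureau, New York, 1986.

\bibitem[Ge]{Ge} I. M. Gelfand, \emph{The cohomology of infinite dimensional
Lie algebras; some questions of integral geometry}, Actes du Congr\`es
International des Math\'ematiciens (Nice, 1970), vol. 1, 95--111.

\bibitem[GF]{GF} I. M. Gelfand and D. B. Fuks, \emph{Cohomology of the Lie
algebra of formal vector fields}, Izv. Akad. Nauk SSSR Ser. Mat. 34 (1970),
322--337.

\bibitem[GKF]{GKF} I. M. Gelfand, D. I. Kalinin and D. B. Fuks,
\emph{Cohomology of the Lie algebra of Hamiltonian formal vector fields},
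Funct. Anal. Appl. 6 (1972), 193--196.

\bibitem[GS]{GS} V. Guillemin and S. Sternberg, \emph{Supersymmetry and
equivariant de Rham theory}, Springer, Berlin, 1999.

\bibitem[Ko]{Ko} M. Kontsevich, \emph{Rozansky-Witten invariants via formal
geometry}, Compositio Math. 115 (1999), 115--127.

\bibitem[KM]{KM} D. Kotschick and S. Morita, \emph{The Gelfand-Kalinin-Fuks
class and characteristic classes of transversely symplectic foliations},
arXiv:0910.3414.

\bibitem[Me]{Me} S. Metoki, \emph{Non-trivial cohomology classes of Lie
algebras of volume preserving formal vector fields}, thesis, University of
Tokyo, 2000.

\bibitem[MSS]{MSS} S. Morita, T. Sakasai and M. Suzuki, \emph{Computations in
formal symplectic geometry and characteristic classes of moduli spaces},
Quantum Topol. 6 (2015), 139--182.

\bibitem[Mu]{Mu} S. Murthy, \emph{The growth of the $\frac1{16}$-BPS index in
4d $\mathcal N=4$ SYM}, arXiv:2005.10843.

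\bibitem[NT]{NT} R. Nest and B. Tsygan, \emph{Algebraic index theorem}, Comm.
Math. Phys. 172 (1995), 223--262.

\bibitem[Pe]{Pe} J. Perchik, \emph{Cohomology of Hamiltonian and related formal
vector field Lie algebras}, Topology 15 (1976), 395--404.

\bibitem[Wr]{Wr} E. M. Wright, \emph{Asymptotic partition formulae I. Plane
partitions}, Quart. J. Math. Oxford 2 (1931), 177--189.

\end{thebibliography}

\end{document}
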